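\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Contact structures with positive entropy in every almost contact class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of odd dimension at least five. We ask whether $M$ carries a contact structure that forces all of its Reeb flows to be chaotic. The only obstruction turns out to be the existence of an almost contact structure.
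\begin{theorem*}
Every homotopy class of almost contact structures on $M$ contains a contact structure for which all Reeb flows, and more generally all positive contactomorphisms, have positive topological entropy.
\end{theorem*}
Alves and Meiwes found such contact structures on $S^3\times S^2$ and on exactly fillable manifolds of dimension at least seven. We need no filling, and we include the five-sphere. In dimension three the statement is false.

The proof carries Dahinden's comparison of positive paths with Reeb flows over to Liouville cobordisms with a hypertight negative end.
\end{abstract}

\maketitle

\section{Introduction and result}\label{sec:intro}

We begin with the terminology needed for the main theorem. Manifolds and maps are smooth, and contact structures are co-oriented.

An \emph{almost contact structure} on a manifold $M$ is a co-oriented hyperplane field with a complex structure. A contact structure determines one up to homotopy. Given a contact form $\alpha$, a path of contactomorphisms $\varphi^t$ with $\varphi^0=\id$ is generated by its \emph{contact Hamiltonian} $h_t$, defined by $h_t\circ\varphi^t=\alpha(\frac{d}{dt}\varphi^t)$. A contactomorphism is \emph{positive} if it is the time-1-map of a path with $h_t>0$. The Hamiltonian can then be chosen 1-periodic in $t$, see~\cite[Section~2]{D1} and~\cite{FLS}. The Reeb flow of $f\alpha$ is the case $h_t=1/f$.

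For a diffeomorphism $\varphi$ of a closed manifold and a closed submanifold $S$ put
$$\gamma_{\rm vol}(\varphi;S)\ =\ \limsup_{j\to\infty}\frac1j\log\Vol(\varphi^j(S)),$$
where the volume is taken in any Riemannian metric. By Yomdin's theorem~\cite{Y}, the topological entropy $h_{\rm top}(\varphi)$ is at least $\gamma_{\rm vol}(\varphi;S)$. Following~\cite{AM}, we say that a contact structure \emph{has positive entropy} if each of its Reeb flows has positive topological entropy. We determine which manifolds of dimension at least five carry such a structure.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $2n-1\geq5$. Every homotopy class of almost contact structures on $M$ contains a contact structure $\xi=\ker\alpha_0$ with the following property. There are a Legendrian sphere $\Lambda$ and a constant $a>0$ such that the time-1-map $\varphi$ of every 1-periodic contact Hamiltonian $h>0$ satisfies
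$$h_{\rm top}(\varphi)\ \geq\ \gamma_{\rm vol}(\varphi;\Lambda)\ \geq\ a\,\min h .$$
\end{theorem}

In particular the Reeb flow of $f\alpha_0$ has entropy at least $a/\max f$.

\begin{corollary}
A closed manifold of dimension at least five carries a contact structure with positive entropy if and only if it carries an almost contact structure. In particular, $S^5$ carries one.
\end{corollary}

The first contact structures with positive entropy were the spherizations of manifolds with complicated loop space, treated by Macarini--Schlenk~\cite{MS}. Dahinden~\cite{D1} extended their result to positive contactomorphisms. Many examples in dimension three are due to Alves~\cite{Al} and Alves--Colin--Honda~\cite{ACH}; see~\cite{CGGM} for a recent survey.

The closest earlier work is that of Alves--Meiwes~\cite{AM}. They constructed contact structures with positive entropy on $S^3\times S^2$, on the spheres of dimension at least seven, and on every manifold of dimension at least seven that admits an exactly fillable contact structure. Dahinden~\cite{D2} showed that their criterion also applies to positive contactomorphisms. These results rest on the wrapped Floer homology of a filling. They leave open the five-sphere and the manifolds without a known exact filling, and they do not prescribe the homotopy class.

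\begin{remark}
The mechanism of our estimate comes from~\cite{D1}. There a positive path is sandwiched between two Reeb flows, and the monotone deformations yield continuation maps. What is compared is not the size of the Floer groups but the size of their images in a fixed target, the homology of a loop space. Our target is the group ring of a closed Lagrangian submanifold, and we need only the lower half of the sandwich.

Two geometric constructions make this applicable to an arbitrary $M$. Theorem~\ref{hypertight} supplies a substitute for the missing filling. Lemma~\ref{pushoff} lets us change the manifold by surgery without disturbing the short Reeb chords that generate the growth.
\end{remark}

\begin{remark}
Several further ideas are borrowed. Producing exponential growth by multiplying finitely many chords is the method of~\cite{AM}. The map from Floer homology to the group ring is a version of Abouzaid's~\cite{Ab}. Floer theory with a hypertight negative end appears in~\cite{AFM,CO}. Passing from a convenient contact manifold to a prescribed one by Weinstein handles is the strategy of~\cite{BCS,La,BGMZ}. The contact manifolds in Section~\ref{sec:hypertight} are spinal open books~\cite{LVW}, and the cobordisms there are instances of Avdek's Liouville connected sum~\cite{Av}.
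\end{remark}

The following statements show how the theorem relates to fillings and to the dimension bound.

\begin{example}\label{examples}
\begin{enumerate}
\item If the homotopy class contains a Weinstein fillable contact structure, then $\xi$ can be chosen Weinstein fillable. This applies to the standard class on $S^5$.
\item If $M$ is aspherical, then no contact structure on $M$ is Weinstein fillable, although Theorem~\ref{main} applies.
\item No contact structure on $S^3$ has positive entropy.
\end{enumerate}
\end{example}
They are verified in Section~\ref{sec:examples}.

\section{Recollections}\label{sec:recollections}

We first quote the results from contact topology that we use. Then we state the two theorems on which the proof of Theorem~\ref{main} rests. Their proofs are postponed to Sections~\ref{sec:hypertight} and~\ref{sec:floer}.

A \emph{Liouville cobordism} from $\partial_-W$ to $\partial_+W$ is a compact exact symplectic manifold $(W,d\lambda)$ whose Liouville field points inwards along $\partial_-W$ and outwards along $\partial_+W$. The restrictions $\alpha_\pm$ of $\lambda$ to the boundary are contact forms. The completion $\widehat W$ is obtained by attaching the ends $(-\infty,0]\times\partial_-W$ and $[0,\infty)\times\partial_+W$, with $\lambda=e^\sigma\alpha_\pm$. A contact form is \emph{hypertight} if it has no contractible closed Reeb orbit.

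\begin{theorem}\label{existence}
\begin{enumerate}
\item {\rm\cite{BEM}} Every homotopy class of almost contact structures on a closed manifold contains a contact structure.
\item {\rm\cite{Gi,BHH}} Every closed connected contact manifold of dimension at least three is the contact open book of a Weinstein domain $(F,\lambda)$ and an exact symplectomorphism $\psi$ supported in the interior of $F$.
\end{enumerate}
\end{theorem}

In (2) the boundary of $F$ is connected if $\dim F\geq4$, and it can be made connected by stabilization if $\dim F=2$. So we may assume that $\psi^*\lambda=\lambda+dS$ with $S=0$ near $\partial F$.

Let $M$ be an almost contact manifold with hyperplane field $\zeta$. An \emph{$M$-structure} on a manifold $N$ is a map $f:N\to M$ together with a stable isomorphism $TN\cong f^*\zeta$. It makes $N$ stably complex. Closed manifolds with $M$-structure form bordism groups, and $M$ itself has the $M$-structure given by the identity.

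\begin{theorem}\label{surgery}
Let $M$ and $N$ be closed connected almost contact manifolds of dimension $2n-1\geq5$.
\begin{enumerate}
\item {\rm\cite[Section~3]{BCS}} Suppose that $N$ has an $M$-structure which induces its stable complex structure and is bordant to $M$. Then there is an almost complex cobordism from $N$ to $M$ that consists of handles of index at most $n$ and induces the given homotopy classes of almost contact structures at both ends.
\item {\rm\cite{El}, \cite[Chapters~7 and~13]{CE}} Suppose that $N$ is contact and that an almost complex handle of index at most $n$ is attached to it. After a $C^0$-small isotopy of the attaching sphere and a homotopy of the almost complex structure, the handle is a Weinstein handle, attached in an arbitrarily small neighbourhood of the sphere.
\end{enumerate}
\end{theorem}

Part (1) is the cobordism version of the Filling Theorem of Bowden--Crowley--Stipsicz, with $M$ itself as the reference space. The next theorem is the main new ingredient. It implies that the bordism class of $M$ has a hypertight representative.

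\begin{theorem}\label{hypertight}
For every closed connected contact manifold $\Gamma$ there is a Liouville cobordism $V$ from $\Gamma$ to some $\Gamma'$ with the following properties.
\begin{enumerate}
\item There is a retraction $r:V\to\Gamma$ and an isomorphism of symplectic vector bundles $TV\cong r^*(TV|_\Gamma)$ that is the identity over $\Gamma$.
\item There is a map $\kappa$ from $V$ to a torus that is constant on $\Gamma$ and sends every closed Reeb orbit of $\Gamma'$ to a non-contractible loop.
\end{enumerate}
In particular the contact form on $\Gamma'$ is hypertight. If $\dim\Gamma\geq3$, then $\Gamma'$ is connected.
\end{theorem}

We turn to Floer homology. Let $W$ be a Liouville cobordism whose negative boundary is empty or hypertight. A properly embedded exact Lagrangian $K\subset\widehat W$ is \emph{conical} if it avoids the negative end and, for large $\sigma$, is the cylinder over a closed Legendrian $\partial K\subset\partial_+W$. Isotopies of conical Lagrangians are required to be cylindrical outside a fixed compact set. Such an isotopy is \emph{positive} if $\partial K_t$ moves positively transversely to the contact structure.

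Let $R^t$ be the Reeb flow on $\partial_+W$. Fix a function $H(\sigma)$ on the positive end with $0\leq H'\leq e^\sigma$, with $H=0$ near $\sigma=0$ and with $H'=e^\sigma$ for $\sigma\geq1$. Extend it by zero, and let $\widehat R^t$ be its Hamiltonian flow. This flow is the identity on $W$ and equals $\id\times R^t$ for $\sigma\geq1$. Finally, fix a closed exact Lagrangian $Q\subset W$ with a local system $E$ of $\FF_2$-vector spaces.

\begin{theorem}\label{floer}
There are $\FF_2$-vector spaces $\Mcal(K)=\HF(K,(Q,E))$ for conical $K$, and $\HF(K',K)$ for conical $K,K'$ with disjoint boundaries, together with associative products
$$\HF(K'',K')\otimes\HF(K',K)\to\HF(K'',K),\qquad \HF(K',K)\otimes\Mcal(K)\to\Mcal(K').$$
They are natural under $\widehat R^t$ and have the following properties.
\begin{enumerate}
\item If $K$ and $K'$ are transverse, then $\dim\HF(K',K)\leq\#(K\cap K')$. If $K$ meets $Q$ transversely in a single point $y$, then $\Mcal(K)=E_y$.
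\item An isotopy $K_t$ induces an isomorphism $\Mcal(K_0)\to\Mcal(K_1)$. If each $K_t$ meets $Q$ transversely in a single point $y(t)$, this is the parallel transport along $y$.
\item If the isotopy is positive and $\partial K_0\cap\partial K_1=\emptyset$, then this isomorphism is the product with an element of $\HF(K_1,K_0)$.
\item Let $X\subset\widehat W$ be a Liouville domain whose interior contains $Q$ and $K\cap K'$. Suppose that $K$ and $K'$ are tangent to the Liouville field near $\partial X$ and outside $X$. Then the product $\HF(K',K)\otimes\Mcal(K)\to\Mcal(K')$ agrees with the one computed in $\widehat X$.
\end{enumerate}
\end{theorem}

The quantity that we shall estimate is
$$\rk(K',K)\ =\ \dim\operatorname{im}\Big(\HF(K',K)\to\Hom\big(\Mcal(K),\Mcal(K')\big)\Big).$$
Suppose that $K_0,\dots,K_3$ have pairwise disjoint boundaries, and that there are positive isotopies from $K_0$ to $K_1$ and from $K_2$ to $K_3$. The elements given by~(3) act as isomorphisms. Multiplying by them on both sides and using associativity gives
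\begin{equation}\label{sandwich}
\rk(K_3,K_0)\ \geq\ \rk(K_2,K_1).
\end{equation}
This is our counterpart of the monotonicity inequality in~\cite[Section~4]{D1}.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Let $Q$ be the product of a closed oriented hyperbolic surface and a flat torus of dimension $n-2$. Fix $q\in Q$ and two loops $\gamma_1,\gamma_2:[0,1]\to Q$ at $q$, of constant speed, that freely generate a subgroup of $\pi=\pi_1(Q,q)$. Choose $\ell_0$ such that both loops are shorter than $\ell_0-1$. Let $E$ be the local system on $Q$ given by the regular representation $\FF_2[\pi]$.

The unit cosphere bundle $S^*Q$ bounds the disc bundle $D^*Q$, and its Reeb flow $R^t$ is the geodesic flow. Put
$$\Lambda_y=S^*_yQ,\qquad \Lambda=\Lambda_q,\qquad C=\bigcup_{0\leq t\leq\ell_0}R^t\Lambda .$$
Since $Q$ has nonpositive curvature, $\Lambda$ has only finitely many Reeb chords below any given length.

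\subsection*{The contact structure}
The set $C$ has dimension $n$, so general position does not separate it from the attaching sphere of a handle of index $n$. We use the Reeb flow instead.

\begin{lemma}\label{pushoff}
Let $N$ be a closed manifold with a contact form that contains a neighbourhood of $C$ in $S^*Q$, with its contact form. Then every closed submanifold $P\subset N$ of dimension at most $n-1$ can be moved off $C$ by a smooth isotopy.
\end{lemma}

\begin{proof}
Choose $\ell'>\ell_0$ such that $R^t\Lambda$ stays in this neighbourhood for $0\leq t\leq\ell'$. Call $x\in\Lambda$ \emph{special} if it is the initial or the final point of a chord of $\Lambda$ of length at most $\ell'$. Let $Z$ be the union of $\Lambda$ and the finitely many arcs $\{R^tx\mid 0\leq t\leq\ell'\}$ with $x$ special. By general position we may assume that $P\cap Z=\emptyset$. Choose a function $f\geq0$ on $N$ with zero set $Z$, and consider the flow of $f$ times the Reeb field.

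A Reeb orbit can enter $C$ only through $\Lambda$, where $f$ vanishes. So the complement of $C$ is forward invariant under this flow. A point of $P\cap C$ has the form $R^tx$ with $0<t\leq\ell_0$ and $x$ not special. The arc $\{R^sx\mid t\leq s\leq\ell'\}$ misses $Z$ and ends outside $C$, because otherwise $x$ would be special. Hence every point of $P$ eventually lies outside $C$. Since $P$ is compact and $C$ is closed, one time works for all of $P$.
\end{proof}

By Theorem~\ref{existence}~(1), the given class on $M$ contains a contact structure. Apply Theorem~\ref{hypertight} to it. We obtain a connected manifold $Y$ with a hypertight contact form, and by property~(1) the cobordism $V$ is a bordism of $M$-structures between $M$ and $Y$. Since $Q$ is stably parallelizable, the complex tangent bundle of $D^*Q$ is stably trivial. So $S^*Q$, with a constant map to $M$, is null-bordant.

Join $D^*Q$ to the upper end of a collar $[-1,0]\times Y$ by a Weinstein 1-handle attached away from $C$. The new positive boundary $Y\#S^*Q$ is connected and bordant to $M$. Theorem~\ref{surgery}~(1) provides a sequence of almost complex handles of index at most $n$ that leads from it to $M$. We attach them one at a time. At each step we move the attaching sphere off $C$ by Lemma~\ref{pushoff}, and then we apply Theorem~\ref{surgery}~(2). A neighbourhood of $C$ survives each step, together with its contact form.

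The result is a Liouville cobordism $W$ from $Y$ to $M$ that contains $D^*Q$. Put $\alpha_0=\lambda|_M$. Then $\xi=\ker\alpha_0$ lies in the given homotopy class, and $(M,\alpha_0)$ shares a neighbourhood $\Ucal$ of $C$ with $S^*Q$. We write $R^t$ also for the Reeb flow of $\alpha_0$.

The Liouville flow extends the inclusion of $D^*Q$ to an embedding $T^*Q\subset\widehat W$ that preserves the Liouville forms. It identifies the cone over $\Ucal$ with $[0,\infty)\times\Ucal$, where $|p|=e^\sigma$. Choose a geodesic ball $B$ around $q$, of radius less than $\ell_0-1$, such that $S^*Q|_{\overline B}\subset\Ucal$. For $y\in B$ the fibre $L_y=T^*_yQ$ is a conical Lagrangian in $\widehat W$ with boundary $\Lambda_y$. Put $L=L_q$.

\subsection*{Growth for the Reeb flow of $\alpha_0$}

\begin{lemma}\label{growth}
Let $\ell\in(\ell_0-1,\ell_0)$ be such that the Legendrians $R^{j\ell}\Lambda\subset M$, $j\in\ZZ$, are pairwise disjoint. Then for all $m\geq1$,
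$$\rk\big(\widehat R^{(m+1)\ell}L,\ \widehat R^{\ell}L\big)\ \geq\ 2^m .$$
\end{lemma}

\begin{proof}
Each $\widehat R^tL$ meets $Q$ transversely in the single point $q$, so $\Mcal(\widehat R^tL)=E_q$.

We first work in $T^*Q$, viewed as the completion of $D^*Q$. For $i=1,2$ consider the isotopy
$$t\ \mapsto\ \widehat R^{t\ell}\big(T^*_{\gamma_i(t)}Q\big),\qquad t\in[0,1],$$
from $L$ to $\widehat R^\ell L$. The contact form evaluates on the velocity of its boundary to at least $\ell-|\dot\gamma_i|>0$, so the isotopy is positive. At time $t$ it meets $Q$ only in $\gamma_i(t)$. By Theorem~\ref{floer}~(2) and~(3), some element of $\HF(\widehat R^\ell L,L)$ acts on $E_q$ as the holonomy $g_i$ of $\gamma_i$.

These isotopies need not exist in $\widehat W$. However, the part of $\widehat R^\ell L$ outside $D^*Q$ lies in the cone over $C$. So $\widehat R^\ell L$ is the same Lagrangian whether it is formed in $T^*Q$ or in $\widehat W$. Theorem~\ref{floer}~(4), applied to $X=\{|p|\leq e^2\}\subset\widehat W$, shows that $g_1$ and $g_2$ are also realized by elements of $\HF(\widehat R^\ell L,L)$ computed in $\widehat W$.

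The map $\widehat R^{j\ell}$ is the identity near $Q$. By naturality, $g_1$ and $g_2$ are therefore realized by elements of $\HF(\widehat R^{(j+1)\ell}L,\widehat R^{j\ell}L)$ for every $j$. Taking products over $j=1,\dots,m$, we realize all words of length $m$ in $g_1$ and $g_2$. These are $2^m$ distinct elements of $\pi$, and they act on $\FF_2[\pi]$ by linearly independent operators.
\end{proof}

\subsection*{The sandwich}
Let $h$ be a 1-periodic contact Hamiltonian on $(M,\alpha_0)$ with $c=\min h>0$, let $\varphi^t$ be its flow, and put $\varphi=\varphi^1$. Fix an integer $T$ so large that $m=\lfloor cT/\ell_0\rfloor-1$ is at least $1$. Let $\operatorname{pr}:S^*Q|_B\to B$ be the projection, and define
$$G(x,t)=\operatorname{pr}(\varphi^tx)$$
on the open set of those $(x,t)\in\Lambda\times(0,T)$ for which $\varphi^tx\in S^*Q|_B$. Almost every $y\in B$ is a regular value of $G$ for which $\Lambda_y$ is disjoint from $\Lambda$ and from $\varphi^T\Lambda$. Fix such a $y$, and put $n_T(y)=\#G^{-1}(y)$. We claim that
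\begin{equation}\label{count}
n_T(y)\ \geq\ 2^m .
\end{equation}

We first turn the points of $G^{-1}(y)$ into Lagrangian intersections, using the standard Lagrangian trace of a Legendrian isotopy, cf.~\cite{Ch}. Let $\chi:\RR\to[0,1]$ vanish near $(-\infty,0]$, equal $1$ on $[1,\infty)$, and have positive derivative wherever $0<\chi<1$. For $\varepsilon>0$ and $s\in[0,T]$ put
$$\iota_s(\sigma,x)=\varphi^{s\chi(\varepsilon\sigma)}x,\qquad w_s=\alpha_0(\partial_\sigma\iota_s),\qquad (\sigma,x)\in[0,\infty)\times\Lambda .$$
Let $K_s$ be the union of $L\cap W$ and the image of
$$(\sigma,x)\ \mapsto\ \big(\sigma,\ R^{w_s(\sigma,x)}\,\iota_s(\sigma,x)\big).$$
This map pulls $e^\sigma\alpha_0$ back to $e^\sigma(w_s\,d\sigma+dw_s)=d(e^\sigma w_s)$. In the variables $(\varepsilon\sigma,x)$ the function $w_s$ tends to zero in $C^1$ as $\varepsilon\to0$. So for small $\varepsilon$ the $K_s$ form an isotopy of conical Lagrangians with $K_0=L$ and $\partial K_s=\varphi^s\Lambda$.

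The intersections of $K_T$ with $L_y$ lie in the positive end. They are the solutions of $R^{w_T}\iota_T\in\Lambda_y$. In the variables $(\varepsilon\sigma,x)$ this is a $C^1$-small perturbation of the condition $\iota_T\in\Lambda_y$, which is cut out transversely and has $n_T(y)$ solutions. For small $\varepsilon$, Theorem~\ref{floer}~(1) thus gives
\begin{equation}\label{upper}
n_T(y)\ \geq\ \dim\HF(K_T,L_y)\ \geq\ \rk(K_T,L_y).
\end{equation}

By Sard's theorem, the lengths of the Reeb chords between two closed Legendrians form a null set. So we can choose $\ell\in(\ell_0-1,\ell_0)$ such that, for all $j\neq0$, the Legendrian $R^{j\ell}\Lambda$ is disjoint from $\Lambda$, $\Lambda_y$ and $\varphi^T\Lambda$. Put $b=(m+1)\ell/T$, so that $b<c$. Let $y(t)$, $t\in[0,1]$, be the radial geodesic in $B$ from $y$ to $q$. Consider the isotopies
\begin{align*}
t&\ \mapsto\ \widehat R^{t\ell}L_{y(t)} &&\text{from $L_y$ to $\widehat R^\ell L$},\\
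s&\ \mapsto\ \widehat R^{b(T-s)}K_s &&\text{from $\widehat R^{(m+1)\ell}L$ to $K_T$}.
\end{align*}
Since $R^t$ preserves $\alpha_0$, the form $\alpha_0$ evaluates on their boundary velocities to at least $\ell-|\dot y|>0$ and $c-b>0$, respectively. Both isotopies are therefore positive. By~\eqref{sandwich} and Lemma~\ref{growth},
$$\rk(K_T,L_y)\ \geq\ \rk\big(\widehat R^{(m+1)\ell}L,\widehat R^\ell L\big)\ \geq\ 2^m .$$
Together with~\eqref{upper}, this proves~\eqref{count}.

\subsection*{Volume growth}
The generating vector field of $\varphi^t$ is bounded, and so is the differential of $\operatorname{pr}$. The area formula and the periodicity of $h$ give constants $c_1,c_2$, independent of $T$, such that
$$\int_B n_T(y)\,dy\ \leq\ c_1\int_0^T\Vol(\varphi^t\Lambda)\,dt\ \leq\ c_2\sum_{j=0}^{T-1}\Vol(\varphi^j\Lambda).$$
By~\eqref{count}, the left side is at least $\Vol(B)\,2^{cT/\ell_0-2}$. Hence $\gamma_{\rm vol}(\varphi;\Lambda)\geq c\log2/\ell_0$. In view of Yomdin's theorem, Theorem~\ref{main} holds with $a=\log2/\ell_0$.\qed

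\section{Proof of Theorem~\ref{hypertight}}\label{sec:hypertight}

We argue by induction on the dimension. The idea is to write $\Gamma$ as an open book, to enlarge the page by means of the induction hypothesis, and to replace the disc normal to the binding by an annulus. Each closed Reeb orbit is then detected either by the annulus or by the enlarged page.

\subsection*{The annulus}
Let $(D,\beta)$ be a disc with its radial Liouville form, and choose an arc $J\subset\partial D$ with a coordinate $\theta\in[0,1]$ such that $\beta|_J=d\theta$. Attach to $D$ a collar $[0,1]\times\partial D$, and then a Weinstein 1-handle away from $\{1\}\times J$. This gives a Liouville annulus $(A,\beta)$. It contains the strip $\Sigma=[0,1]\times J$, which runs from $\partial D$ to $\partial A$ and on which $\beta=e^sd\theta$.

Choose a retraction $r_A:A\to D$ that projects $\Sigma$ onto $J$ and maps the rest of $A\setminus D$ into $\partial D\setminus J$. The identity of $TD$ extends to a symplectic isomorphism $TA\cong r_A^*TD$, because $\operatorname{Sp}(2)$ is connected. Choose also a homotopy equivalence $\kappa_A:A\to S^1$ that is constant on $D\cup\Sigma$.

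If $\Gamma$ is a circle, then $V=A\setminus\operatorname{int}D$, with $r_A$ and $\kappa_A$, proves the theorem.

\subsection*{The cobordism}
Now let $\dim\Gamma\geq3$. By Theorem~\ref{existence}~(2), $\Gamma$ is the open book of a pair $(F,\psi)$ with $\partial F$ connected. We have $\psi^*\lambda=\lambda+dS$, where $\psi=\id$ and $S=0$ near $\partial F$.

Apply the induction hypothesis to $\partial F$. After multiplying the Liouville form of the resulting cobordism by a large constant and inserting a piece of the symplectization of $\partial F$, we can glue this cobordism to $F$. We obtain a Liouville domain $(F',\lambda)$ containing $F$, together with:
\begin{itemize}
\item a retraction $r_F:F'\to F$ with $r_F(F'\setminus F)\subset\partial F$, and a symplectic isomorphism $TF'\cong r_F^*TF$ that is the identity over $F$;
\item a map $\kappa_F$ from $F'$ to a torus that is constant on $F$ and sends every closed Reeb orbit of $\partial F'$ to a non-contractible loop.
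\end{itemize}

For a constant $k>0$ consider
$$V_0=(F'\times A)\setminus\operatorname{int}(F\times D)\qquad\text{with the form}\qquad\lambda+k\beta .$$
After rounding the corners, this is a Liouville cobordism from $\partial(F\times D)$ to $\partial(F'\times A)$. We insert the monodromy along $F\times\Sigma$. Let $\tau(\theta)$ be $0$ near $\theta=0$ and $1$ near $\theta=1$. On $F\times\Sigma$ replace the Liouville form by
$$\lambda+d(\tau S)+k\,e^sd\theta .$$
Near $\theta=1$ this form equals $\psi^*\lambda+k\beta$. So we can cut along $F\times\{\theta=1\}$ and reglue by $\psi$. Nothing changes near $\partial F\times\Sigma$. Call the result $V$.

The symplectic form on $F\times\Sigma$ is still $d\lambda+k\,d\beta$. The $\partial_s$-component of the new Liouville field is $1+\tau'Se^{-s}/k$, which is positive for large $k$. Thus $V$ is a Liouville cobordism. Its negative boundary is the union of $\partial F\times D$ and the mapping torus of $\psi$, with the usual contact form of the open book. So it is $\Gamma$. Let $\Gamma'$ be its positive boundary. It is connected because $\partial(F'\times A)$ is.

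\subsection*{Property (1)}
If $(x,z)\in V_0$, then $r_F(x)\in\partial F$ or $r_A(z)\in\partial D$. So $r_F\times r_A$ retracts $V_0$ onto $\partial(F\times D)$. It is covered by the direct sum of the two bundle isomorphisms.

Over $F\times\Sigma$ this retraction and its bundle map are the identity in the factor $F$. All other points that are mapped to $F\times J$ land in $\partial F\times J$, near which $\psi$ is the identity. Both maps are therefore compatible with the regluing. They descend to $V$ and give~(1).

\subsection*{Property (2)}
The map $\kappa=\kappa_F\times\kappa_A$ is constant on $F\times(D\cup\Sigma)$. So it descends to $V$ and is constant on $\Gamma$. The manifold $\Gamma'$ consists of three parts, each invariant under the Reeb flow. Write $\alpha=\lambda|_{\partial F'}$, and let $\theta$ also denote a coordinate on $\partial A$ with $\beta|_{\partial A}=d\theta$.
\begin{itemize}
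\item The first part fibres over $\partial A$ with fibre $F'$. The differential of the contact form is $d\lambda$, so the Reeb field is a positive multiple of $\partial_\theta$. A closed orbit covers a component of $\partial A$ with nonzero degree, and is detected by $\kappa_A$.
\item The second part is $\partial F'\times A$, with the form $\alpha+k\beta$. Its Reeb field is the Reeb field $R_\alpha$ of $\alpha$. A closed orbit is a closed orbit of $\partial F'$ times a point, and is detected by $\kappa_F$.
\item The third part is the rounded corner $\partial F'\times[0,1]\times\partial A$, with a form $f_1(u)\alpha+f_2(u)d\theta$, where $u\in[0,1]$. Its Reeb field is
$$\frac{f_2'R_\alpha-f_1'\partial_\theta}{f_1f_2'-f_1'f_2},$$
so $u$ is constant along orbits. If $f_1'(u)\neq0$, a closed orbit winds around the annulus and is detected by $\kappa_A$. Otherwise it is a closed orbit of $\partial F'$ times a point, and is detected by $\kappa_F$.
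\end{itemize}
This proves~(2) and completes the induction.\qed

\section{Proof of Theorem~\ref{floer}}\label{sec:floer}

If $\partial_-W$ is empty, the theorem is standard. The groups, the products, the isomorphisms in~(2) and the continuation elements in~(3) are constructed in~\cite[Section~3]{GPS}, see also~\cite{Se}. A local system on the closed Lagrangian $Q$ is included by weighting each curve with the parallel transport along its side on $Q$.

The second statement of~(1) holds because, by exactness, there is no nonconstant strip from an intersection point to itself. For the second statement of~(2), divide the isotopy into short pieces. The strips that define the isomorphism of a short piece have small energy and stay near the intersection point.

Statement~(4) follows from the integrated maximum principle~\cite[Lemma~7.2]{AS}. Choose the perturbations supported in the interior of $X$, and the almost complex structures of contact type near $\partial X$. Then no curve leaves $X$. This argument uses nothing about the complement of $X$ except exactness.

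All these constructions count discs with finitely many boundary punctures that solve a perturbed Cauchy--Riemann equation, with fixed or moving Lagrangian boundary conditions. Exactness bounds their energy, and the maximum principle keeps them below some level in the positive end.

Suppose now that $(Y,\alpha)=\partial_-W$ is hypertight. On the negative end we use no Hamiltonian perturbation and one fixed cylindrical almost complex structure adapted to $\alpha$. Every curve has its boundary outside the negative end, so transversality is achieved as usual. The constructions and their proofs then go through unchanged, once the curves are known to stay in a compact set. This is the content of the next lemma, an application of Hofer's bubbling argument~\cite{Ho}.

\begin{lemma}
Let $u_i$ be a sequence of solutions of one of these equations, with energy at most $\mathcal E$ and with images below a fixed level in the positive end. Then the images of the $u_i$ lie in a compact subset of $\widehat W$.
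\end{lemma}

\begin{proof}
Give $\widehat W$ a metric that is translation invariant on the negative end. Give the domains metrics of uniformly bounded geometry, with strip-like ends and necks of width one. Every point of a domain is then at uniformly bounded distance from its boundary, and the boundary is mapped to a fixed compact set. So it suffices to bound $|du_i|$.

Suppose that $\sup|du_i|\to\infty$. Rescale around points $z_i$ where $|du_i|$ is at least half its supremum, and pass to a subsequence. There are two cases.

\emph{Case 1: the points $u_i(z_i)$ stay in a compact set.} The limit is a nonconstant holomorphic plane or half-plane $v$ in $\widehat W$. In the second case its boundary lies on a compact part of an embedded exact Lagrangian. Let $g$ be the metric defined by $d\lambda$ and the limiting almost complex structure. The $g$-area of $v$ is at most $\mathcal E$. By the length--area inequality there are circles, respectively semicircles, with radii tending to infinity whose images have $g$-length tending to zero.

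The form $\lambda$ is $g$-bounded on the image of $v$, since on the negative end its norm is $e^{\sigma/2}$. So its integrals over these curves tend to zero. For a half-plane, the two endpoints of the semicircle approach each other in the Lagrangian. By exactness the integral of $\lambda$ over the boundary segment between them also tends to zero. Stokes' theorem now shows that $v$ has zero area, a contradiction.

\emph{Case 2: the points $u_i(z_i)$ escape into the negative end.} The rescaled distance from $z_i$ to the boundary of the domain tends to infinity. After translation in $\sigma$, the limit is a nonconstant holomorphic plane $v$ in $\RR\times Y$.

We bound its Hofer energy. Choose a level $\sigma_i\in[-2,-1]$ of the negative end that is regular for $u_i$, and let $Z_i$ be the preimage of the part of the end below this level. It is a compact surface in the interior of the domain, on which $u_i$ is holomorphic. For every nondecreasing function $\phi:\RR\to[0,1]$,
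$$\int_{Z_i}u_i^*d(\phi\,\alpha)\ =\ \phi(\sigma_i)\int_{\partial Z_i}u_i^*\alpha\ =\ \phi(\sigma_i)\,e^{-\sigma_i}\int_{Z_i}u_i^*d\lambda\ \leq\ e^2\mathcal E .$$
The integrand on the left is nonnegative, and the bound is invariant under translation of $\phi$. So $v$ has finite Hofer energy. By~\cite[Theorem~31]{Ho}, the projections to $Y$ of a sequence of large circles converge to a closed Reeb orbit. This orbit is contractible in $Y$, which contradicts the hypertightness of $\alpha$.
\end{proof}

Finally, $\widehat R^t$ is the identity on the negative end and preserves $\sigma$ and $\lambda$ for $\sigma\geq1$. It therefore takes admissible Floer data to admissible Floer data. This gives the naturality and completes the proof of Theorem~\ref{floer}.\qed

\section{Complementary examples}\label{sec:examples}

We verify the three statements of Example~\ref{examples}.

For the first, let $X$ be a Weinstein filling of a contact structure in the given class. In Section~\ref{sec:proof} take $Y=\partial X$, and use $X$ in place of the collar $[-1,0]\times Y$. Then $W$ is a Weinstein domain with boundary $(M,\xi)$. It has no negative boundary, so Theorem~\ref{floer} applies and the rest of the proof is unchanged. Taking for $X$ the ball in $\CC^3$, we obtain a Weinstein fillable contact structure with positive entropy in the standard class on $S^5$.

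For the second, suppose that an aspherical $M$ of dimension $2n-1\geq5$ bounds a Weinstein domain $X$. Then $X$ is built from $M$ by handles of index at least $n\geq3$, so the inclusion induces an isomorphism of fundamental groups. As $M$ is aspherical, the inclusion has a left homotopy inverse and is injective in homology. But it kills the fundamental class, a contradiction. Thus for $T^5$, or for any almost contact hyperbolic manifold of dimension at least five, the conclusion of Theorem~\ref{main} cannot be reached through Weinstein fillings.

For the third, Geiges, Hedicke and Sa\u{g}lam~\cite{GHS} showed that every contact structure on $S^3$ has a Reeb flow with a Morse--Bott first integral $f$. Suppose that such a flow had an ergodic measure of positive entropy. At almost every point the stable direction, the unstable direction and the flow direction would span the tangent space, and $df$ vanishes on all three. So the measure would be carried by the critical set of $f$. This set consists of invariant closed manifolds of dimension at most two, on which every flow has zero entropy~\cite{Yo}. By the variational principle, the Reeb flow has zero topological entropy. The dimension bound in Theorem~\ref{main} is therefore sharp.

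\end{document}
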